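\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathcal F}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tt}{\mathsf t}
\newcommand{\Ts}{\mathsf s}
\newcommand{\Ta}{\mathsf a}
\newcommand{\Tb}{\mathsf b}
\newcommand{\Tc}{\mathsf c}

\begin{document}

\title[Dimension of harmonic currents, arbitrary singularities]{The dimension of harmonic currents on foliated surfaces with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\FF$ be any singular holomorphic foliation on any compact complex surface, and let $T$ be an extremal directed harmonic current which is not closed. We prove that the transversal measures of $T$ are exact dimensional, and that their dimension is the Furstenberg entropy divided by the modulus of the Lyapunov exponent. Deroin, Dupont and Kleptsyn obtained this for algebraic surfaces, hyperbolic singularities and foliations without foliated cycle. We remove these three assumptions. The cohomological formula for the exponent acquires a residue at each node and each saddle-node of the reduced foliation. As an application, Brunella's bound $\frac{d-1}{d+2}$ extends to foliations of $\mathbb P^2$ with non linearizable saddles and with a large class of degenerate singularities.
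\end{abstract}

\maketitle

\part{Overview, statements and notations}

{\bf Overview.} Let $\FF$ be a holomorphic foliation with isolated singularities on a compact complex surface $S$, and let $S^*$ be its regular part. By a \emph{harmonic current} we mean a non zero positive $dd^c$-closed $(1,1)$-current $T$ whose product with the local $1$-forms defining $\FF$ vanishes. Such currents exist \cite{BS}. In a foliation box with leaf coordinate $z$ and transverse coordinate $t$,
\begin{equation}\label{local}
T=\int \tau(\cdot,t)\,[\D\times\{t\}]\ \nu(dt),
\end{equation}
where $\nu$ is a Radon measure and the functions $\tau(\cdot,t)$ are positive and harmonic \cite{BS,DNS1}. A holomorphic transversal $\Sigma=\{z=z(t)\}$ thus carries the measure $T_{|\Sigma}:=\tau(z(t),t)\,\nu(dt)$. Closed harmonic currents are called \emph{foliated cycles}. We say that $T$ is \emph{extremal} if it spans an extremal ray of the cone of harmonic currents.

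Deroin, Dupont and Kleptsyn \cite{DDK} proved that $T_{|\Sigma}$ is exact dimensional, of dimension $h_D/|\lambda|$, when $S$ is algebraic, all singularities are hyperbolic and there is no foliated cycle. In that case $T$ is unique up to a constant \cite{DNS2}, so it is extremal and not closed. Their proof depends on linearization, on the negativity of $\lambda$, and above all on Nguyen's integrability theorem for the holonomy cocycle \cite{N1}. We give a proof which uses none of these results, and which applies to every foliation on every compact complex surface.

\medskip
{\bf Entropy, residues and Lyapunov exponent.} The \emph{dynamical (Furstenberg) entropy} \cite{Ka,DDK} is
\[ h_D=h_D(T):=\int_{S^*} d_\FF\log\tau\wedge d^c_\FF\log\tau\wedge T. \]
To define the exponent, we reduce the singularities by blow-ups (Seidenberg's theorem, see \cite{Br1}) and replace $T$ by its strict transform. Near a singular point $p$, the reduced foliation is generated in suitable coordinates by one of the following vector fields $V$, see \cite{Br1,MR}.
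\begin{itemize}
\item \emph{Ordinary point}: $V=a_1x(1+o(1))\partial_x+a_2y(1+o(1))\partial_y$, with $a_1a_2\neq0$ and $a_1/a_2\notin\mathbb R_+$. These are the hyperbolic points and the saddles, linearizable or not.
\item \emph{Node}: $V=a_1x\partial_x+a_2y\partial_y$, with $a_1,a_2>0$ and $a_1/a_2\notin\mathbb Q$. We set $\psi:=\log|xy|$.
\item \emph{Saddle-node}: $V=x^{k+1}\partial_x+\big(y(1+\kappa x^k)+x^{k+1}g(x,y)\big)\partial_y$, with $k\ge1$, $\kappa\in\mathbb C$ and $g$ holomorphic. We set $\psi:=-\Re\frac1{kx^k}+(\Re\kappa)\log|x|$.
\end{itemize}
In the last two cases, for a small neighborhood $B$ of $p$, the \emph{residue} is
\begin{equation}\label{res}
\Res_p(T):=\lim_{R\to+\infty}\int_{B\cap\{-R-1<\psi<-R\}}d\psi\wedge d^c\psi\wedge T.
\end{equation}
The \emph{Lyapunov exponent} is the following number, computed on the reduced foliation, whose normal bundle is denoted by $N_\FF$:
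\begin{equation}\label{lyap}
\lambda=\lambda(T):=-\,T\cdot N_\FF+\sum_{p\ \text{node or saddle-node}}\Res_p(T).
\end{equation}
Theorem \ref{limit} will show that, for $T$ of mass one, $\lambda$ is the exponential rate, in probability, of the derivative of the holonomy along Brownian paths. Under the assumptions of \cite{DDK} there is no residue, and $h_D/|\lambda|$ is the quotient considered there.

\medskip
{\bf Results.}

\begin{theorem}\label{main}
Let $\FF$ be a singular holomorphic foliation on a compact complex surface, and let $T$ be an extremal harmonic current which is not closed. Then the residues exist and are finite, $0<h_D<\infty$ and $\lambda<0$. For every holomorphic transversal $\Sigma\subset S^*$,
\[ \lim_{r\to0}\frac{\log T_{|\Sigma}(\D_t(r))}{\log r}=\frac{h_D}{|\lambda|}\qquad\text{for $T_{|\Sigma}$-a.e. } t. \]
In particular, if $T_{|\Sigma}\ne0$, its Hausdorff dimension equals $h_D/|\lambda|>0$.
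\end{theorem}

It follows that $\lambda$ does not depend on the choices made. Extremality is the usual ergodicity assumption. Closed currents have to be excluded: linear foliations of tori have $h_D=\lambda=0$, and their transverse invariant measures can have dimension $0$, $1$ or $2$. The residues are not a formal correction. For instance, we shall see that every node in the support of $T$ has a positive residue.

\begin{corollary}\label{plane}
Let $\FF$ be a foliation of degree $d\geq2$ on $\mathbb P^2$. Assume that it has a reduction with no node, no saddle-node, and whose exceptional curves are all invariant. Then every extremal non closed harmonic current has transverse dimension in $\big(0,\frac{d-1}{d+2}\big]$.
\end{corollary}

\medskip
{\bf Outline of the proof of Theorem \ref{main}.} We run the leafwise Brownian motion of an ambient hermitian metric.

{\bf First step.} Near a saddle-node, the form $dx/x$ is square integrable against $T$ (Proposition \ref{dxx}). This combines the sectorial normalization with a global energy inequality.

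{\bf Second step.} We compute the growth in probability of the holonomy derivative. The function $\psi$ is a local martingale along the paths, and the residue measures its failure to be a martingale (Proposition \ref{defect}).

{\bf Third step.} We cover $S^*$ by infinitely many boxes of uniform geometry. A typical path crosses subexponentially many of them, and it never meets a plaque near which the transversal mass is exponentially small (Proposition \ref{thick}).

{\bf Fourth step.} The mass of a transversal disc carried along a path is a supermartingale, and it decreases at least at rate $h_D$. By the third step the disc cannot become large (Proposition \ref{forward}). It follows that the holonomy cocycle is cohomologous to a \emph{non positive} cocycle, for which the ergodic theorem needs no integrability assumption.

{\bf Fifth step.} The fourth step bounds the local dimension from below. The same supermartingale, followed along the reversed paths, bounds it from above.

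\medskip
{\bf Notes and related results.} The use of Brownian motion and of its additive cocycles goes back to Garnett and Candel \cite{Ga,Ca}. Without residues, formula \eqref{lyap} and the negativity of $\lambda$ are due to \cite{De,DK} in the non singular case and to \cite{N2} for hyperbolic singularities. There the growth rate holds almost surely, while we only claim it in probability. From \cite{DDK} we take two ideas: to follow round discs from box to box, and to move the estimate to a fixed point by means of the natural extension. That positive Furstenberg entropy forces contraction is a principle due to Ledrappier \cite{Le}.

The bound $\frac{d-1}{d+2}$ was found by Brunella \cite{Br2} for conformal harmonic currents, and proved in \cite{DDK} for hyperbolic singularities. An upper bound for the dimension in the case of Riccati foliations appears in \cite{DD}. Brown and Rodriguez Hertz \cite{BRH} recently established exact dimensionality for contracting random walks of diffeomorphisms, under moment and entropy conditions.

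On K\"ahler surfaces, Lemma \ref{energy} is the finite energy theorem of Forn\ae ss and Sibony \cite{FS}; see \cite{CT} for related work on non K\"ahler surfaces. The vanishing of the Lelong number in Lemma \ref{ordinary} was proved in \cite{N3} for hyperbolic points and in \cite{Ch} for some linear saddles.

\medskip
{\bf Notations.} We take $dd^c=\frac i\pi\partial\bar\partial$ and drop the index $\FF$ from leafwise operators. The letters $c,C$ denote positive constants which may change from line to line.

\smallskip
{\small
\begin{tabular}{ll}
$\omega$, $\mu$ & hermitian form on $S$ with $dd^c\omega=0$ (Gauduchon), $\mu=T\wedge\omega$\\
$\rho$ & smooth function $\ge1$ on $S^*$, $-\frac12\log(|x|^2+|y|^2)$ near singular points\\
$\delta$ & norm of the morphism $T_\FF\to TS$, so that locally $\delta\asymp|V|$\\
$K_\FF$, $\vartheta$ & dual of $T_\FF$, and its local section defined by $\vartheta(V)=1$\\
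$T\cdot L$ & value of $T$ on a curvature form of the line bundle $L$\\
$\beta$ & the leafwise $1$-form $d\log\tau$\\
$|\alpha|^2$ & leafwise $2$-form: $|df|^2=df\wedge d^cf$, and $|\alpha|^2=|\Re\alpha|^2$ in type $(1,0)$\\
$\D_t(r)$ & disc of center $t$ and radius $r$; $\D(r)=\D_0(r)$
\end{tabular}}

\part{Harmonic currents and singular points}

\section{Harmonic currents}

\subsection{Extremal currents}
Let $F\subset S$ be a proper analytic subset, and let $T'$ be a positive $(1,1)$-current of finite mass on $S\setminus F$ with $dd^cT'\le0$. By \cite[Theorem 1.3]{DS}, its extension by zero satisfies the same inequality, and is closed if $T'$ is closed. By Stokes' formula this extension is $dd^c$-closed. We refer to these facts as the \emph{extension theorem}.

\begin{lemma}\label{extremal}
Let $T$ be extremal and not closed. Then
\begin{enumerate}
\item every measurable union of leaves has zero or full $\mu$-measure,
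\item $\beta\neq0$ $\mu$-a.e., and hence $h_D>0$,
\item $T$ has no mass on any leaf.
\end{enumerate}
\end{lemma}

\begin{proof}
If $A$ is a measurable union of leaves, then $1_AT$ is $dd^c$-closed on $S^*$ by \eqref{local}, hence on $S$. This gives (1). Apply (1) to the leaves on which $\tau$ is constant. They cannot have full measure since $T$ is not closed, and on the other leaves the zeros of $\beta$ are isolated. This gives (2). If a leaf $L$ has positive mass, then $T=\tau[L]$ for a positive harmonic function $\tau$ on $L$. The extension theorem applies to $\min(\tau,c)[L]$, so $\min(\tau,c)$ is harmonic for every $c>0$. Thus $\tau$ is constant, which contradicts (2).
\end{proof}

\subsection{Lelong numbers and reduction}
Let $p$ be a singular point. Skoda's Lelong--Jensen formula \cite{Sk} shows that $dd^c\rho\wedge T$ has finite mass near $p$, and that the quotient by $r^2$ of the euclidean mass of $T$ in the ball of radius $r$ decreases to a limit $\ell_p\ge0$ as $r\to0$. Summing over shells in a small neighborhood $B_p$ of $p$, we get
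\begin{equation}\label{skoda}
\int_{S^*}|dd^c\rho\wedge T|<\infty,\qquad \int_{B_p\cap\{\rho\le R\}}e^{2\rho}\,d\mu\le C(\ell_p+o(1))R\quad(R\to\infty).
\end{equation}
By the first property, the lift of $T$ to the blow-up of $p$ has finite mass. Its extension by zero, the strict transform, is a harmonic current by the extension theorem. It has the same entropy and transversal measures as $T$, and it inherits (1)--(3).

\emph{From now on $\FF$ is reduced, $T$ satisfies (1)--(3) of Lemma \ref{extremal}, and $\mu(S)=1$.} The normalization does not affect $h_D/|\lambda|$.

\subsection{An energy inequality}

\begin{lemma}\label{energy}
Let $B\subset S$ be a small bidisc. Every smooth $(0,1)$-form $\alpha$ with compact support in $B$ satisfies $\big|\int\partial\alpha\wedge T\big|\le C\|\bar\partial\alpha\|_{L^2}$.
\end{lemma}

\begin{proof}
We use Buchdahl's criterion \cite{Bu1,Bu2}, valid on all compact complex surfaces. It states that if a smooth real $dd^c$-closed $(1,1)$-form $\varphi$ satisfies $\int\varphi^2>0$, $\int\varphi\wedge\omega>0$ and $\int_D\varphi>0$ for every curve $D$, then $\varphi+dd^cf>0$ for some smooth function $f$. In that case $\int\varphi\wedge T\geq0$.

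Let $\theta=\partial\alpha+\bar\partial\bar\alpha$, the $(1,1)$-part of $d(\alpha+\bar\alpha)$. It is $dd^c$-closed, and Stokes' formula gives $\int_D\theta=0$ and $\int\theta^2=-2\int\bar\partial\alpha\wedge\partial\bar\alpha$. Near $\overline B$ we can write $\partial\omega=\bar\partial\sigma$ with $\sigma$ smooth. Two integrations by parts then give $|\int\theta\wedge\omega|\le C\|\bar\partial\alpha\|_{L^2}$. So the criterion applies to $\omega+\theta$ whenever $\|\bar\partial\alpha\|_{L^2}\le c$, and yields $2\Re\int\partial\alpha\wedge T\ge-1$. It remains to multiply $\alpha$ by complex numbers.
\end{proof}

\section{Saddle-nodes}

\subsection{Sectorial first integrals}
Let $p$ be a saddle-node. Consider the $2k$ sectors of opening $7\pi/4k$ in the $x$-plane which are bisected by the rays where $x^k$ is purely imaginary. On each of them, choose a branch of
\[ \zeta:=-\frac1{kx^k}+\kappa\log x,\qquad\text{so that } |e^\zeta|\asymp e^\psi . \]
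The Hukuhara--Kimura--Matuda theorem \cite{HKM,MR} provides a holomorphic function $\tilde y(x,y)$, defined for $x$ in the sector and $|x|,|y|<r_0$, such that $\tilde y-y\to0$ uniformly as $x\to0$ and $\tilde ye^{-\zeta}$ is a first integral.

\begin{lemma}\label{graphs}
After adding a constant to $\psi$, there is an arbitrarily small bidisc $B=\{|x|<r_1,\,|y|<r_2\}$ and a holomorphic function $w(x)$ on $\{0<|x|\le r_1,\ \psi\ne0\}$ whose graph is invariant, with $|w|\le r_2/4$. The function $\Upsilon:=-\log(|y-w(x)|/2r_2)$ satisfies on $\overline B\cap\{\psi\neq0\}$:
\begin{enumerate}
\item $\Upsilon\ge0$, and $\Upsilon\le\log8$ where $|y|\ge r_2/2$;
\item along the leaves, $\xi:=d(\Upsilon+\psi)$ is harmonic and $|\xi|^2\le C|dx/x|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $r_2$. Around a ray where $x^k$ is real, two of the sectors overlap. Let $\tilde y,\tilde y'$ be the associated functions. On this overlap, the leaf $\{\tilde y=0\}$ has an equation $\tilde y'=c_1e^\zeta$. If $\psi\to+\infty$ along the ray, then $c_1=0$ because $\tilde y'$ is bounded. If $\psi\to-\infty$, then $|c_1e^\zeta|\le r_2/8$ on $\{\psi<-C_0\}$ for $C_0$ large. For $r_1$ small, the set $\{0<|x|\le r_1,\ \psi\ne-C_0\}$ has $2k$ components, one around each of these rays. In both cases the curves $\{\tilde y=0\}$ and $\{\tilde y'=c_1e^\zeta\}$ glue to the required graph over the component. We replace $\psi$ by $\psi+C_0$, which does not change \eqref{res}.

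Item (1) is clear. Subtracting the differential equations of $y$ and $w$ gives $d\log(y-w)=d\zeta+O(1)\,dx$ along the leaves, whence (2).
\end{proof}

\subsection{The energy of $dx/x$}

\begin{proposition}\label{dxx}
Near a saddle-node, $\int|dx/x|^2\wedge T<\infty$.
\end{proposition}

\begin{proof}
We work in one sector. We assume that $\Im\zeta\to+\infty$ on its bisector, the other case being symmetric. For $1\ll R_0\ll R_1$ let
\[ \mathcal W=\{\Im\zeta+|\Re\zeta|>R_0\},\qquad \mathcal W'=\{|\zeta|\ge R_1,\ \Im\zeta\ge-\tfrac12|\Re\zeta|\}. \]
Then $\mathcal W$ is stable under upward translations and contains $\D_\zeta(c|\zeta|)$ for every $\zeta\in\mathcal W'$. After multiplying $\tilde y$ by a constant, $(\zeta,\tilde y)\in\mathcal W\times\D$ are coordinates. The $2k$ sets $\mathcal W'\times\D$ cover a neighborhood of $p$, except for the null set $\{x=0\}$. Put
\[ Y=-\log|\tilde y|,\qquad N=Y+\Re\zeta . \]
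We discard the null leaf $\{\tilde y=0\}$. On the other local leaves $N$ is constant, and $\zeta$ identifies such a leaf with $\mathcal W_N:=\mathcal W\cap\{\Re\zeta<N\}$. Formula \eqref{local} holds in this chart, with $\tau$ positive and harmonic on each $\mathcal W_N$. Since $|dx/x|^2\asymp|d\zeta/\zeta|^2$, we must show that $\mathfrak m:=|d\zeta/\zeta|^2\wedge T$ is finite on $\mathcal W'\times\D$. On $\{0<Y<2\}$ the norm $|V|$ is bounded below, so
\begin{equation}\label{strip}
\int_{\{0<Y<2\}}|d\zeta|^2\wedge T<\infty .
\end{equation}
Two regions of $\mathcal W'\times\D$ remain.

\emph{Region I: $Y\ge1$ and $N\le4|\zeta|$.} Here $Y\le5|\zeta|$. On a given leaf, the segment from $\zeta$ to $\zeta+3iY$ stays at distance at least $cY$ from $\partial\mathcal W_N$. The disc of center $\zeta+3iY$ and radius $2Y$ lies in $\mathcal W$, and the concentric disc of radius $Y$ lies in $\mathcal W_N$. Let $\zeta^*=\zeta+3iY+Y-1$, a point of the line $\{Y=1\}$. Harnack's inequality and $0\notin\mathcal W$ give
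\[ \tau(\zeta)\le CY\tau(\zeta^*),\qquad Y\le|\zeta^*|\le21|\zeta|,\qquad \D_{\zeta^*}(1)\subset\mathcal W_N . \]
The coordinates $(Y,\Im\zeta^*)$ preserve the area $dA$. Therefore, on each leaf,
\[ \int_{\rm I}\frac{\tau\,dA}{|\zeta|^2}\le C\int\frac{\tau(\zeta^*)}{|\zeta^*|^2}\Big(\int_0^{|\zeta^*|}Y\,dY\Big)d\Im\zeta^*\le C\int_{\{0<Y<2\}}\tau\,dA , \]
where the last step is the mean value property. By \eqref{strip}, $\mathfrak m(\mathrm I)<\infty$.

\emph{Region II: $N\ge4|\zeta|$.} Here $\tau$ varies by a bounded factor on each arc $\mathcal W'\cap\{|\zeta|=\text{const}\}$, by Harnack's inequality. So it suffices to bound $\int_{\rm II}\chi_1(\arg\zeta)\,d\mathfrak m$, where $\chi_1\ge0$ is a non zero bump function supported in $(2\pi/3,5\pi/6)$. Let $\chi_2\geq0$ be a bump function supported in $[1/2,4]$ and equal to $1$ on $[1,2]$. For each power of two $K\ge2R_1$, choose a smooth function $F$ supported in $[\log R_1-1,\,3\log K]$, with $|F'|\le1$, which is non decreasing up to $\log K$ and has slope $1$ on $[\log R_1,\log K]$. The form
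\[ \alpha=\chi_1(\arg\zeta)\,\chi_2(N/K)\,F(\log|\zeta|)\ d\bar\zeta/\bar\zeta \]
is smooth, with compact support in the chart. Only the factor $\chi_2$ contributes to $\bar\partial\alpha$. The $L^2$ norm of a $(0,2)$-form does not depend on the metric, and in the coordinates $\log\zeta$, $\log(\tilde ye^{-\zeta})$ we find $\|\bar\partial\alpha\|^2_{L^2}\le C(\log K)^3/K$. On the leaves, $\Re(i\partial\alpha)$ is a constant multiple of $\chi_1\chi_2F'\,|d\zeta/\zeta|^2$. The function $\chi_1\chi_2F'$ is negative only where $|\zeta|\ge K\ge N/4$, hence in Region I. Lemma \ref{energy} thus yields
\[ \int_{{\rm II}\cap\{K\le N\le2K\}}\chi_1\,d\mathfrak m\le C\,\mathfrak m\big({\rm I}\cap\{K/2\le N\le4K\}\big)+C\frac{(\log K)^{3/2}}{K^{1/2}} . \]
The sum over $K$ is finite.
\end{proof}

\part{A Limit Theorem for the holonomy derivative}

\section{Leafwise Brownian paths}

\subsection{The dynamical system $(\Gamma,\sigma,W)$}
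Let $\gamma$ be the leafwise diffusion with generator $f\mapsto dd^cf/\omega$ and initial law $\mu$. For a leafwise $2$-form $\Xi$, we write $\Xi[\Ts,\Tt]$ for the integral of $(\Xi/\omega)\circ\gamma$ over the time interval $[\Ts,\Tt]$. The It\^o integral of a real leafwise $1$-form $\alpha$ is a local martingale $M^\alpha_\Tt$ with quadratic variation $2|\alpha|^2[0,\Tt]$. If locally $\alpha=df$, It\^o's formula reads
\begin{equation}\label{ito}
\int_{\gamma[0,\Tt]}\alpha=M^\alpha_\Tt+(dd^cf)[0,\Tt].
\end{equation}

\begin{proposition}\label{BM}
The diffusion a.s. has infinite lifetime, and $\mu$ is stationary and ergodic. For every singular point $p$,
\begin{equation}\label{hit}
\operatorname{Prob}\big(\gamma[0,1]\text{ meets }B_p\cap\{\rho\ge R\}\big)\le C(\ell_p+o(1))/R .
\end{equation}
Time reversal on $[0,\Tt]$ multiplies the law of $\gamma|_{[0,\Tt]}$ by $\exp\int_{\gamma[0,\Tt]}\beta$.
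\end{proposition}

\begin{proof}
We begin with the last assertion, for the paths which survive up to time $\Tt$. Using chains of foliation boxes, the homotopy classes of leafwise paths split into countably many Borel families. Each is parametrized by a transverse coordinate $t$ and by the leaf coordinates $z,z'$ of the endpoints. On such a family the law is $\tau(z,t)\,p_\Tt(z,z')\,\omega(dz)\,\omega(dz')\,\nu(dt)$ times the Brownian bridge, where $p_\Tt$ is the minimal heat kernel of the universal cover of the leaf. The kernel and the bridge are symmetric. So reversal only replaces $\tau(z,t)$ by its continuation $\tau(z',t)$, as claimed.

The density $\exp\int\beta$ is a positive local martingale starting at $1$. Hence the law of $\gamma(\Tt)$ is at most $\mu$. Let $\chi\geq0$ be smooth, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$, and let $F=\chi(\rho/R)1_{B_p}$. By \eqref{ito}, the probability in \eqref{hit} is at most $\int F\,d\mu+\int|dd^cF\wedge T|$, and \eqref{skoda} gives the stated bound. A path with finite lifetime leaves all compact subsets of $S^*$. So a.e. path survives up to time $1$, the law of $\gamma(\Tt)$ equals $\mu$ for $\Tt\le1$, and then for all $\Tt$.

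Finally, the heat kernel is positive. An invariant set of the time one Markov operator therefore agrees a.e. with a union of leaves, and Lemma \ref{extremal} gives ergodicity.
\end{proof}

Let $\Gamma$ be the space of leafwise paths parametrized by $\mathbb R$, with the shifts $\sigma_\Tt$ and the stationary law $W$. The map $\sigma_1$ is ergodic. The reversed path $\check\gamma(\Tt):=\gamma(-\Tt)$ has law $\exp(\int\beta)\,W$ on every interval $[0,\Tt]$.

\subsection{Visits to a singular point}
Around each singular point $p$ we fix a small bidisc $B=B_p$, given by Lemma \ref{graphs} if $p$ is a saddle-node. We may assume that $\mu(\overline B)<1$ and that
\[ X:=-\log|x|\ge1,\qquad Y:=-\log|y|\geq1\qquad\text{on } B. \]
Let $B'=\frac12B$, except at a node, where $B'$ is the image of $B$ by the flow of $V$ at time $-1$. A \emph{visit} is an interval $[\Ta,\Tb]$, where $\Ta$ is a first entrance time in $\overline{B'}$ after a stay outside $B$, and $\Tb$ is the next exit time from $B$. For a function $F$ of a visit, let
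\[ \E_pF:=\E\sum_{\text{visits with }0\le\Ta<1}F . \]
Stationarity gives, for every leafwise $2$-form $\Xi\ge0$,
\begin{equation}\label{campbell}
\int_{B'}\Xi\wedge T\le\E_p\,\Xi[\Ta,\Tb]\le\int_B\Xi\wedge T .
\end{equation}
In particular $\E_p(\Tb-\Ta)\le1$. The mean exit time from $B$ is bounded below on $\partial B'$, so $\E_p1<\infty$. By the strong Markov property, $\E_p$ is the expectation for a Brownian path started from a finite measure on $\partial B'$ and stopped on $\partial B$. We abbreviate $f(\gamma(\Tt))$ to $f(\Tt)$.

\subsection{Subexponential approach to the singular set}
The function
\[ Q:=\rho+e^{-\rho}/\delta \]
will measure the number of foliation boxes needed to cover a region.

\begin{proposition}\label{tempered}
Almost surely, $\sup_{|\Tt|\le n}\log Q(\Tt)=o(n)$.
\end{proposition}

\begin{proof}
For the term $\rho$, apply \eqref{hit} with $R=e^{\epsilon n}$ and the Borel--Cantelli lemma. The term $e^{-\rho}/\delta$ is bounded outside the visits to saddle-nodes. Near a saddle-node $\delta\asymp|x|^{k+1}+|y|$, so that $\log(e^{-\rho}/\delta)\le C+kX1_{\{Y\ge X\}}$. Let $F$ and $X^*$ be the suprema of $X1_{\{Y\ge X\}}$ and of $|X-X(\Ta)|$ during a visit. Distinguishing whether $X^*\ge X(\Ta)/2$ or not, we get
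\[ F\le3X^*+2X(\Ta)\,1_{\{\sup Y\ge X(\Ta)/2\}} . \]
By Doob's inequality, \eqref{campbell} and Proposition \ref{dxx}, $X^*$ is square integrable for $\E_p$. Since $Y$ is a positive supermartingale, the last term has conditional mean at most $4\min(X(\Ta),Y(\Ta))$, and this is bounded on $\partial B'$. Thus $F$ and $\Tb-\Ta$ are $\E_p$-integrable. Both are therefore a.s. $o(|\Ta|)$ as $|\Ta|\to\infty$, which proves the claim.
\end{proof}

\section{Lyapunov exponent and dynamical entropy}

\subsection{Ordinary points}

\begin{lemma}\label{ordinary}
Let $p$ be ordinary. Then $\ell_p=0$. If $\alpha$ is a leafwise $1$-form supported in $B_p$ with $|\alpha|^2\le C|\vartheta|^2$, then $M^\alpha_\Tt/\Tt\to0$ in probability.
\end{lemma}

\begin{proof}
Let $P=X+Y$ and $v=XY/P$. As $a_1/a_2\notin\mathbb R_+$, we have along the leaves
\[ -dd^cv=\frac2{P^3}\Big|Y\frac{dx}x-X\frac{dy}y\Big|^2\ge c\,\frac{|\vartheta|^2}P . \]
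The function $v$ is positive, and bounded on $\partial B'$. So \eqref{ito} and \eqref{campbell} give $\int_{B'}P^{-1}|\vartheta|^2\wedge T<\infty$.

Let $\rho_0$ be smooth off $p$, supported in $B'$ and equal to $\rho$ near $p$. Let $\chi$ be a compactly supported smooth function equal to $1$ on $[0,1]$. Since $\rho_0\le CP$ and $|d\rho_0|^2+|dP|^2\le C|\vartheta|^2$,
\[ \big|dd^c\big(\rho_0\,\chi(P/R)\big)-\chi(P/R)\,dd^c\rho_0\big|\le C\,1_{\{P\ge R\}}P^{-1}|\vartheta|^2 . \]
The function $\rho_0\chi(P/R)$ is smooth on $S$, and $T$ has no mass on the axes. Integrating against $T$ and letting $R\to\infty$, we obtain $\int_{S^*}dd^c\rho_0\wedge T=0$. Now modify $-\rho_0$ in the ball of radius $r$ into a smooth function, plurisubharmonic in that ball, whose $dd^c$ is at least $c\,\omega/r^2$ in the ball of radius $r/2$. Testing $dd^cT=0$ on it shows that the integral of $dd^c\rho_0\wedge T$ outside the ball of radius $r$ is at least $c\,\ell_p$. Hence $\ell_p=0$.

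By \eqref{hit}, with probability tending to $1$ the path $\gamma[0,\Tt]$ avoids $B_p\cap\{\rho\ge\Tt\}$. Since $|\vartheta|^2\asymp e^{2\rho}\omega$, \eqref{skoda} shows that the It\^o integral of $1_{\{\rho\le\Tt\}}\alpha$ over $[0,\Tt]$ has variance $o(\Tt^2)$.
\end{proof}

\subsection{Residues}

\begin{proposition}\label{defect}
Let $p$ be a node or a saddle-node, and let $J=\psi(\Tb)-\psi(\Ta)$. Then $\E_pJ^-<\infty$. The limit \eqref{res} exists in $[0,+\infty]$ and equals $\E_pJ$.
\end{proposition}

\begin{proof}
For $R\ge0$, let $\phi=\phi_R$ be the convex $C^1$ function with $\phi''=1_{(-R-1,-R)}$ and $\phi(s)=s$ for $s\ge-R$. Let $\Xi=\phi''(\psi)|d\psi|^2=dd^c\phi(\psi)$. We shall prove
\begin{equation}\label{two}
\E_pJ^-<\infty\qquad\text{and}\qquad\E_p\big[\phi(\psi(\Tb))-\phi(\psi(\Ta))\big]=\E_p\,\Xi[\Ta,\Tb].
\end{equation}
This suffices. Indeed $\phi_R'$ increases to $1$, so the left side of the equality tends to $\E_pJ$ as $R\to\infty$. Away from $p$ we have $|d\psi|^2\le C\omega$ on the leaves, so $\int_{B\setminus B'}\Xi\wedge T\to0$, and the same holds for any smaller neighborhood in place of $B'$. We conclude by \eqref{campbell}.

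At a node, $J=a_1+a_2$ by the choice of $B'$, and $\phi(\psi)$ is bounded on $B$. So \eqref{two} follows from \eqref{ito}. We also see that $\Res_p(T)=(a_1+a_2)\E_p1$, which is positive if $p$ lies in the support of $T$.

Let $p$ be a saddle-node. With the notation of Lemma \ref{graphs}, set $\xi=0$ on $\{\psi=0\}$ and let $K$ be the oscillation of $M^\xi$ during a visit. Proposition \ref{dxx} and Doob's inequality give $\E_pK<\infty$. Moreover,
\begin{equation}\label{osc}
\Upsilon+\psi\text{ varies by at most $K$ on any part of the visit where }\psi\neq0,
\end{equation}
where a part means a subinterval. At each point of $\partial B'\cup\partial B$, either $|\psi|\le C$ or $\Upsilon\le\log8$.

\emph{The negative part of $J$.} We first claim that
\begin{equation}\label{end}
\psi(\Tb)\ge\min(\psi(\Ta),0)-C-K .
\end{equation}
We may assume that $\psi(\Tb)<0$ and $\Upsilon(\Tb)\le\log8$. Then \eqref{end} follows from $\Upsilon\ge0$ and from \eqref{osc}, applied after the last zero of $\psi$, or on the whole visit if there is no zero. Next, let $\Tc$ be the first zero of $\psi$ in the visit, or $\Tb$ if there is none. Since $\psi^+(\Tc)\le\psi^+(\Tb)$, \eqref{end} gives
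\[ -J\le\psi^+(\Ta)-\psi^+(\Tc)+C+K . \]
If $\psi(\Ta)\le C$, this is at most $2C+K$. Otherwise $\Upsilon(\Ta)\le\log8$, and by \eqref{osc} $\psi(\Ta)-\psi(\Tc)\le\Upsilon(\Tc^-)+K$. As $\Upsilon$ is a non negative local martingale before $\Tc$, the conditional mean of $\Upsilon(\Tc^-)$ is at most $\log8$. Hence $\E_pJ^-<\infty$.

\emph{The equality in \eqref{two}.} Let $\Tc_0=\Ta$. Let $\Tc_{2n+1}$ be the first time $\geq\Tc_{2n}$ where $\psi\ge1$, and $\Tc_{2n+2}$ the next zero of $\psi$, all these times being truncated at $\Tb$. We condition on $\gamma(\Ta)$. On $[\Tc_{2n},\Tc_{2n+1}]$ the process $\phi(\psi)$ is bounded. On $[\Tc_{2n+1},\Tc_{2n+2}]$, when this interval is not a point, \eqref{osc} gives $0\le\psi\le(\Upsilon+\psi)(\Tc_{2n+1})+K$. This bound is integrable conditionally on the past of $\Tc_{2n+1}$, because the graph of $w$ lies in null leaves. So optional stopping applies to \eqref{ito} on each of these intervals. As $\phi$ is bounded below, we can add the results:
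\[ \E\big[\phi(\psi(\Tc_{2n}))\,\big|\,\gamma(\Ta)\big]=\phi(\psi(\Ta))+\E\big[\,\Xi[\Ta,\Tc_{2n}]\,\big|\,\gamma(\Ta)\big]. \]
For $n\ge1$ we have $\phi(\psi(\Tc_{2n}))=\phi(\psi(\Tb))1_{\{\Tc_{2n}=\Tb\}}$, and $\Tc_{2n}=\Tb$ for large $n$. Let $n\to\infty$ by monotone convergence. We may then integrate over $\gamma(\Ta)$, since $\phi(\psi(\Tb))-\phi(\psi(\Ta))\ge-J^-$.
\end{proof}

\subsection{The Lyapunov exponent $\lambda$}
At this stage \eqref{lyap} defines $\lambda\in(-\infty,+\infty]$. Let $h_{\gamma[0,\Tt]}$ be the holonomy along $\gamma|_{[0,\Tt]}$.

\begin{theorem}\label{limit}
For every continuous metric on $N_\FF$ over $S^*$, the quantity $\frac1\Tt\log|Dh_{\gamma[0,\Tt]}|$ converges in probability to $\lambda$ as $\Tt\to+\infty$.
\end{theorem}

\begin{proof}
A change of metric adds a term $F\circ\sigma_\Tt-F$ with $F$ finite. By stationarity such a term is $o(\Tt)$ in probability. So we may choose a smooth metric on $S$ equal to $|i_V(dx\wedge dy)|$ on each $B_p$. Write it locally as $e^\varphi|dt|$, and let $\eta=d\varphi$ along the leaves. The curvature form is $\Theta=-dd^c\varphi$, and \eqref{ito} gives
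\[ \log|Dh_{\gamma[0,\Tt]}|=\int_{\gamma[0,\Tt]}\eta=M^\eta_\Tt-\Theta[0,\Tt]. \]
By the ergodic theorem, $\Theta[0,\Tt]/\Tt\to T\cdot N_\FF$.

On $B_p$ we have $\eta=\Re(\operatorname{div}V\cdot\vartheta)$. Lemma \ref{ordinary} shows that the bidiscs around ordinary points contribute $o(\Tt)$ to $M^\eta_\Tt$, in probability. Outside these bidiscs and outside the visits to the other singular points, $\eta$ is bounded, so the contribution has variance $O(\Tt)$. At a node $\eta=d\psi$, and at a saddle-node $|\eta-d\psi|^2\le C|dx/x|^2$. By Proposition \ref{dxx}, replacing $\eta$ by $d\psi$ during these visits makes another error of variance $O(\Tt)$.

For each node or saddle-node, there remains the sum of $J$ over the visits starting in $[0,\Tt)$, up to a term $F\circ\sigma_\Tt-F$ due to the visits in progress at times $0$ and $\Tt$. By Proposition \ref{defect} and the ergodic theorem, this sum divided by $\Tt$ tends to $\Res_p(T)$.
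\end{proof}

\subsection{The dynamical entropy $h_D$}

\begin{proposition}\label{entropy}
We have $h_D\le T\cdot K_\FF<\infty$. Almost surely, $\int_{\check\gamma[0,\Tt]}\beta=h_D\Tt+o(\Tt)$.
\end{proposition}

\begin{proof}
Fix a smooth metric on $K_\FF$, with curvature $\Theta'$. Let $b=|V\tau|\,\|\vartheta\|/\tau$ be the norm of $\partial\log\tau$. The complex flow of $V$ is defined for a uniform time at every point, so $b$ is bounded by Harnack's inequality. The function $V\tau$ is leafwise holomorphic and $dd^c\log\tau=-|\beta|^2$. Hence $dd^c\log b=|\beta|^2-\Theta'$ where $b\ne0$, and the bounded function $v=\frac12\log(\epsilon+b^2)$ satisfies
\[ dd^cv\ge\frac{b^2}{\epsilon+b^2}\big(|\beta|^2-\Theta'\big)\ge-C\omega . \]
By \eqref{ito} and Fatou's lemma, $\Tt\int dd^cv\wedge T\le2\sup|v|$ for all $\Tt$, so this integral is non positive. Since $b>0$ a.e., letting $\epsilon\to0$ gives $h_D\le T\cdot K_\FF$.

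Now \eqref{ito} and Doob's inequality show that $\sup_{0\le\Tt\le1}|\int_{\gamma[0,\Tt]}\beta|$ is integrable and that $\E\int_{\gamma[0,1]}\beta=-h_D$. Apply the ergodic theorem to $\sigma_{-1}$.
\end{proof}

\part{Dimension of transversal measures}

\section{Covering, crossings, discretization}

\subsection{A countable covering by foliation boxes}
For $q\in S^*$, work in one of finitely many charts of $S$. Let $V(q)^\perp$ be orthogonal to $V(q)$ and of the same length, and consider
\[ (z,t)\in\D(4)^2\longmapsto\exp(czV)\big(q+ctV(q)^\perp\big). \]
Since $V$ is Lipschitz, for a small fixed $c$ this map is $C^1$-close to a similarity of ratio $c|V(q)|$, relative to that ratio. Let $q$ run over a maximal $c'$-separated set for the metric $\omega/\delta^2$, with $c'\ll c$. We obtain foliation boxes $(z_j,t_j):U_j\to\D(4)^2$ with the following properties, where the constants do not depend on $j$:
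\begin{itemize}
\item on $U_j$, the euclidean metric is comparable to $\omega/\delta^2$, and $Q$ varies by a bounded factor;
\item the $U_j$ have bounded overlap, and the sets $U_j(1)$ cover $S^*$, where $U_j(r):=\{|z_j|\le r,\ |t_j|\le r\}$.
\end{itemize}
We write \eqref{local} in $U_j$ with $\tau_j(0,\cdot)=1$ and a measure $\nu_j$. Then $\tau_j\asymp1$ on $U_j(3)$. Let $\mathcal J(R)$ be the set of indices $j$ such that $U_j$ meets $\{Q\le R\}$. On these boxes $\rho\le CR$ and $\delta^{-1}\le CRe^\rho$. Integrating $\delta^{-4}\omega^2$ and $\delta^{-2}\mu$ over them and using \eqref{skoda}, we get
\begin{equation}\label{count}
\#\mathcal J(R)\le CR^5,\qquad\sum_{j\in\mathcal J(R)}\nu_j(\overline\D)\le CR^3 .
\end{equation}

For $q\in U_j(2)$ and $r\le1$, the mass of the vertical disc of center $q$ and radius $r$ is
\[ f_j(q,r):=\int_{\D_{t_j(q)}(r)}\tau_j(z_j(q),t)\,\nu_j(dt). \]
It is a \emph{harmonic} function of $q$ along each plaque.

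\begin{lemma}\label{compare}
There is $c_0\in(0,1)$ with the following property. Let $q\in U_j(2)\cap U_{j'}(2)$ and $D=|dt_{j'}/dt_j|(q)$. If $0<\epsilon\le1$ and $r\le c_0\epsilon$, then $Dr\le1$ and
\[ f_{j'}(q,e^{-\epsilon}Dr)\le e^\epsilon f_j(q,r). \]
\end{lemma}

\begin{proof}
The change of coordinates and its inverse are defined on balls of uniform radius around $q$. Their derivatives are uniformly bounded, hence so are their second derivatives on smaller balls. For $c_0$ small, the vertical disc of $U_{j'}$ of center $q$ and radius $e^{-\epsilon}Dr$ is therefore a graph $z_j=z_j(q)+O(r)$ over a subset of $\D_{t_j(q)}(r)$. By Harnack's inequality, the density on this graph is at most $e^{O(r)}\tau_j(z_j(q),\cdot)$.
\end{proof}

\subsection{Crossings}
We cut a path at the following times. Let $\Ts_0=0$. Let $j_i$ be the least index with $\gamma(\Ts_i)\in U_{j_i}(1)$, and let $\Ts_{i+1}$ be the first later time at which $|z_{j_i}|=2$. Almost surely these times are finite and tend to infinity. Put
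\[ \epsilon_i:=(i+1)^{-2},\qquad m_i:=f_{j_i}(\gamma(\Ts_i),c_0\epsilon_i). \]

\begin{proposition}\label{thick}
Almost surely, $\inf_im_ie^{\epsilon\Ts_i}>0$ for every $\epsilon>0$. The same holds for the reversed path $\check\gamma$.
\end{proposition}

\begin{proof}
In the clock $\int\delta^{-2}d\Tt$, the coordinate $z_{j_i}$ moves as a planar Brownian motion of speed comparable to one. Moreover $\delta^{-2}\ge c$. So the integral of $\delta^{-2}$ over $[\Ts_i,\min(\Ts_{i+1},\Ts_i+1)]$ has conditional mean at least $c$, given the past of $\Ts_i$. This also holds for $\check\gamma$, whose density over one crossing is bounded below by Harnack's inequality. Both processes have stationary law $\mu$. Hence, for both of them, for $n\ge1$ and for all Borel sets $E_j\subset\overline\D$,
\begin{equation}\label{cross}
\E\,\#\{i:\ \Ts_i\le n,\ t_{j_i}(\gamma(\Ts_i))\in E_{j_i}\}\le Cn\sum_j\nu_j(E_j).
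\end{equation}

Let $R=e^{\epsilon n}$. The next assertions hold a.s. for all large $n$. By Proposition \ref{tempered}, the boxes used up to time $n$ belong to $\mathcal J(R)$. By \eqref{count}, \eqref{cross} and the Borel--Cantelli lemma, at most $R^4$ indices satisfy $\Ts_i\le n$. For these indices $c_0\epsilon_i\ge R^{-9}$.

For $j\in\mathcal J(R)$, let $E_j=\{t\in\overline\D:\nu_j(\D_t(R^{-9}))\le R^{-24}\}$. Covering $\overline\D$ by $CR^{18}$ sets of diameter less than $R^{-9}$, we see that $\nu_j(E_j)\le CR^{-6}$. The right side of \eqref{cross} is then at most $Cn/R$, which is summable in $n$. Thus $m_i\ge ce^{-24\epsilon n}$ whenever $n$ is large and $\Ts_i\le n$. Since $\epsilon$ is arbitrary, the proposition follows.
\end{proof}

\section{Dynamical entropy and contraction of holonomy maps}

\subsection{Carrying a disc along a path}\label{carry}
Let $A_\Tt:=\log|Dh_{\gamma[0,\Tt]}|$, measured with the metric induced by $\omega/\delta^2$ on $N_\FF$. This is an additive cocycle: $A_{\Tt+\Ts}=A_\Tt+A_\Ts\circ\sigma_\Tt$. Given $0<r\le c_0$, define
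\[ r_0=r,\qquad r_{i+1}=e^{-\epsilon_i}\,|dt_{j_{i+1}}/dt_{j_i}|(\gamma(\Ts_{i+1}))\ r_i . \]
Since $\sum\epsilon_i<2$, the chain rule gives, with uniform constants,
\begin{equation}\label{radius}
r_i\asymp re^{A_\Tt}\qquad\text{for }\Ts_i\le\Tt\le\Ts_{i+1}.
\end{equation}
Let $I\le\infty$ be the first index such that $r_I>c_0\epsilon_I$. For $\Ts_i\le\Tt<\Ts_{i+1}$ and $\Tt\le\Ts_I$, put
\[ Z_\Tt:=e^{-(\epsilon_0+\dots+\epsilon_{i-1})}f_{j_i}(\gamma(\Tt),r_i), \]
and keep $Z$ constant after $\Ts_I$. During a crossing, $Z$ is a bounded harmonic function of the path. At the times $\Ts_i$ it can only jump downwards, by Lemma \ref{compare}. So, given $\gamma(0)$, \emph{the process $Z$ is a positive supermartingale}. By construction,
\begin{equation}\label{stop}
Z_{\Ts_I}\ge e^{-2}m_I\qquad\text{if }I<\infty .
\end{equation}

\subsection{Exponential decay of transversal measures}

\begin{proposition}\label{forward}
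Let $0<\theta<1/2$. There are $r,C>0$ and a set $G\subset\Gamma$ of positive measure on which $I=\infty$ and $Z_\Tt\le Ce^{-(1-2\theta)h_D\Tt}$ for all $\Tt\ge0$.
\end{proposition}

\begin{proof}
Let $\Xi_\epsilon$ be the leafwise $2$-form whose value at $q$ is the infimum of $|d\log f_j(\cdot,r')|^2$ over the radii $r'\le\epsilon$ and the finitely many $j$ with $q\in U_j(2)$. Apply the Besicovitch differentiation theorem for $\nu_j$ to $\tau_j(z,\cdot)$ and $\partial_z\tau_j(z,\cdot)$. It shows that $\Xi_\epsilon$ increases $\mu$-a.e. to $|\beta|^2$ as $\epsilon\to0$. Set
\[ H_\Tt:=\sum_i\Xi_{\epsilon_i}[\min(\Ts_i,\Tt),\min(\Ts_{i+1},\Tt)]. \]
This process does not depend on $r$. The ergodic theorem, applied to each $\Xi_\epsilon$ and to $|\beta|^2$, gives $H_\Tt/\Tt\to h_D$ a.s.

A positive harmonic function $f$ satisfies $dd^cf^\theta=-\theta(1-\theta)f^\theta|d\log f|^2$. Since $r_i\le\epsilon_i$ for $i<I$, the process $Z_\Tt^\theta e^{\theta(1-\theta)H_\Tt}$, stopped at $\Ts_I$, is again a positive supermartingale. By the maximal inequality, there is an event $\Omega_r$ of probability at least $1/2$ on which
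\[ Z_\Tt\le2^{1/\theta}Z_0\,e^{-(1-\theta)H_\Tt}\qquad\text{for all }\Tt\le\Ts_I . \]
On $\Omega_r\cap\{I<\infty\}$, this and \eqref{stop} imply
\[ Z_0\ge e^{-2}\,2^{-1/\theta}\inf_i m_i\,e^{(1-\theta)H_{\Ts_i}} . \]
The right side does not depend on $r$, and it is a.s. positive by Proposition \ref{thick}, because $h_D>0$. On the other hand $Z_0=f_{j_0}(\gamma(0),r)$ tends to $0$ with $r$, because $T$ has no mass on leaves. Hence $W(\Omega_r\cap\{I=\infty\})>0$ for small $r$. We take for $G$ a subset of positive measure of this event on which $(1-2\theta)h_D\Tt-(1-\theta)H_\Tt$ is uniformly bounded above.
\end{proof}

\subsection{A monotone cocycle}
Fix $\theta$, $r$ and $G$ as in Proposition \ref{forward}. For a.e. $\gamma$, the positive integers $n$ with $\sigma_{-n}\gamma\in G$ form a sequence $n_1<n_2<\cdots$ such that $n_{k+1}/n_k\to1$.

\begin{proposition}\label{rate}
We have $\lambda\le0$; in particular the residues are finite. Almost surely,
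\[ A_{n_k}(\sigma_{-n_k}\gamma)=-A_{n_k}(\check\gamma)=\lambda n_k+o(n_k). \]
\end{proposition}

\begin{proof}
Let $u:=\sup_{\Tt\ge0}A_\Tt\geq0$. By \eqref{radius}, $u$ is bounded on $G$. The event $\{u<\infty\}$ is shift invariant, so it has full measure. Since $u\ge A_n+u\circ\sigma_n$, the additive cocycle
\[ \tilde A_n:=A_n+u\circ\sigma_n-u \]
is non positive. By the ergodic theorem, $\tilde A_n/n$ and $\tilde A_n\circ\sigma_{-n}/n$ converge a.s. to $\E\tilde A_1\in[-\infty,0]$. Then $A_n/n$ converges in probability to the same limit, and Theorem \ref{limit} identifies it with $\lambda$. Finally, $A_{n_k}-\tilde A_{n_k}$ evaluated at $\sigma_{-n_k}\gamma$ equals $u(\sigma_{-n_k}\gamma)-u(\gamma)$, which is bounded in $k$.
\end{proof}

\section{Dimension of transversal measures (proof of Theorem \ref{main})}

For a typical path $\gamma$, let $F(s):=f_{j_0}(\gamma(0),s)$, where $0<s\le1$.

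\emph{Lower bound for the dimension.} The path $\sigma_{-n_k}\gamma$ belongs to $G$, and it is at $\gamma(0)$ at time $n_k$. Apply Proposition \ref{forward} at that time, and pass to the box $U_{j_0}$ by Lemma \ref{compare} with $\epsilon=1$. By \eqref{radius} and Proposition \ref{rate}, we obtain radii $s_k$ such that
\begin{equation}\label{lower}
\log s_k=\lambda n_k+o(n_k),\qquad F(s_k)\le Ce^{-(1-2\theta)h_Dn_k}.
\end{equation}
For any Radon measure on the plane, the discs centered at a typical point have mass at least $cs^3$ for all radii $s\le1$, with $c$ depending on the point. Since $h_D>0$, \eqref{lower} thus excludes $\lambda=0$. Hence $\lambda<0$ and $\log s_{k+1}/\log s_k\to1$. As $F$ is non decreasing,
\[ \liminf_{s\to0}\frac{\log F(s)}{\log s}\ge(1-2\theta)\frac{h_D}{|\lambda|}, \]
and $\theta$ is arbitrarily small.

\emph{Upper bound for the dimension.} For each large integer $l$, perform the construction of Section \ref{carry} on the reversed path $\check\gamma$, with initial radius $e^{-l}$. Then $Z_0=F(e^{-l})$. The law of $\check\gamma$ has density $\exp\int\beta$, so $Z_\Tt\exp(-\int_{\check\gamma[0,\Tt]}\beta)$ is a positive supermartingale. By the maximal inequality and the Borel--Cantelli lemma, a.s. for all large $l$,
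\begin{equation}\label{upper}
Z_\Tt\le l^2F(e^{-l})\exp\int_{\check\gamma[0,\Tt]}\beta\qquad\text{for all }\Tt\ge0 .
\end{equation}
By Proposition \ref{rate} and \eqref{radius}, there is a time $n_k=l/|\lambda|+o(l)$ at which the radius $r_i$ exceeds $1$. Hence $\Ts_I\le l/|\lambda|+o(l)$. Proposition \ref{thick} and \eqref{stop} then give $Z_{\Ts_I}\ge e^{-o(l)}$, and Proposition \ref{entropy} gives $\int_{\check\gamma[0,\Ts_I]}\beta\le h_Dl/|\lambda|+o(l)$. Taking $\Tt=\Ts_I$ in \eqref{upper}, we get
\[ F(e^{-l})\ge e^{-h_Dl/|\lambda|-o(l)},\qquad\text{so that}\qquad\limsup_{s\to0}\frac{\log F(s)}{\log s}\le\frac{h_D}{|\lambda|}. \]

The local dimension thus exists and equals $h_D/|\lambda|$ at $\mu$-a.e. point $\gamma(0)$. Holonomy maps are conformal, and by Harnack's inequality they change the transversal measures by locally bounded factors. So the existence and the value of the local dimension depend only on the leaf. By \eqref{local}, the conclusion holds $T_{|\Sigma}$-a.e. on every transversal $\Sigma$. Together with Lemma \ref{extremal} and Propositions \ref{defect}, \ref{entropy} and \ref{rate}, this proves Theorem \ref{main}. \qed

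\section{Foliations of the plane (proof of Corollary \ref{plane})}

Let $\pi:S\to\mathbb P^2$ be a reduction as in the statement, so that all singular points on $S$ are ordinary. Let $E$ be an exceptional curve, and let $L$ be the logarithm of the norm of the canonical section of $\mathcal O(E)$, for a smooth metric with curvature $\Theta_E$. Since $E$ is invariant, it is $\mu$-null, and locally $|dL|^2\le C|\vartheta|^2$ along the leaves. Formula \eqref{ito} reads
\[ L(\gamma(\Tt))-L(\gamma(0))=M^{dL}_\Tt-\Theta_E[0,\Tt]. \]
In probability, the left side is $o(\Tt)$ by stationarity, and $M^{dL}_\Tt=o(\Tt)$ by Lemma \ref{ordinary}. Hence $T\cdot\mathcal O(E)=0$.

The normal and canonical bundles of the reduced foliation differ from $\pi^*\mathcal O(d+2)$ and $\pi^*\mathcal O(d-1)$ by exceptional divisors \cite{Br1}. With $m=T\cdot\pi^*\mathcal O(1)>0$, formula \eqref{lyap} gives $|\lambda|=(d+2)m$, and Proposition \ref{entropy} gives $h_D\le(d-1)m$. Theorem \ref{main} concludes the proof. \qed

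\end{document}
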